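# A Wiener criterion for the Monge–Ampère equation and the optimal regularity of singular solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize, up to a dimensional constant, when a solution of the Monge–Ampère equation stays above a given affine function. The criterion is an explicit iterated series in the volumes of sublevel sets, valid on every bounded convex domain in every dimension. It gives a necessary and sufficient condition for finite slope at a boundary point, two-sided pointwise estimates, and a characterization of the boundary data that produce Pogorelov singularities. We then find the optimal regularity of singular solutions. If $\lambda\le\det D^2u\le\Lambda$, then $D^2u\in L\log^2L$ locally, and for $n\ge3$ no unbounded factor can be gained. Singular sets are always null for the gauge $r^{n-1}M(r)$ if and only if $\int_0 dr/(r\sqrt{M(r)})=\infty$.

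## 1. Introduction

Throughout, $\Omega\subset\mathbb R^n$ is a bounded convex domain, $n\ge2$, and $0<\lambda\le\Lambda$. Inequalities for $\det D^2u$ are meant in the Alexandrov sense.

Suppose an affine function lies below the boundary data of a solution $u$. Does it lie below $u$? If it touches the data at a boundary point, this is the question of finite slope there. If it touches the convex envelope of the data at an interior point, it is the question of whether $u$ has a Pogorelov singularity.

### 1.1 Previous results

**Boundary slopes.** Consider $\det D^2u=|u|^\alpha$ with $u=0$ on $\partial\Omega$. Le [Le] proved that $u$ is Lipschitz when $\alpha>n-2$. For $\alpha=n-2$, Le and Gu [Le, Gu] found the exact logarithmic growth at flat pieces of dimension $n-1$. Estimates under power-type convexity conditions appear in [CJ].

Nie [Ni] proved that the slope is infinite along a $d$-dimensional flat boundary piece if $\alpha\le 2d-n$. He also proved that it is finite if $\alpha>2d-n$ and $\Omega$ lies in a cone with a $d$-dimensional ridge through the point, and he predicted a logarithmic rate at $\alpha=2d-n$. These results do not decide finiteness of the slope at a general boundary point.

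**Singular solutions.** For $n\ge3$, Pogorelov's examples show that solutions need not be strictly convex. Boundary data of class $C^{1,\beta}$ with $\beta>1-2/n$ exclude this [Ur, C1], and contact sets have dimension less than $n/2$ [C2]. Strictly convex solutions of $\lambda\le\det D^2u\le\Lambda$ lie in $W^{2,1+\varepsilon}_{\rm loc}$ [DF, DFS, Sc].

Without strict convexity, the best results known to us are Mooney's. The singular set has zero $\mathcal H^{n-1}$ measure [M1] and can have dimension $n-1$ [M2]. The Hessian lies in $L\log^\varepsilon L$ for some small $\varepsilon(n)>0$, and can fail to lie in $L\log^AL$ for large $A$ [M2].

### 1.2 The criterion

Let $\psi\in C(\overline\Omega)$ be convex, $\psi\ge0$, $\psi\not\equiv0$, and let $0\le\alpha<n$. The main case is $\alpha=0$. Put $m=\min\psi$, and let $k^*$ be the least integer with $2^{k^*}\ge\max\{m,\max\psi-m\}$. The *scales* of $\psi$ are the integers $k\le k^*$ with $2^k\ge m$. For each scale set
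$$S_k=\{x\in\overline\Omega:\psi(x)\le m+2^k\},\qquad b_k=\frac{|S_k|}{2^{k(n-\alpha)/2}},\qquad \|p\|_k=2^{-k}\max_{x,y\in S_k}p\cdot(x-y).$$
The norms $\|\cdot\|_k$ are nonincreasing in $k$.

An *interval* $I=[s,t]$ is a finite set of consecutive scales. A subspace $V\subset\mathbb R^n$ is *$R$-steady on $I$* if $\|p\|_s\le R\|p\|_t$ for all $p\in V$. We call $I$ *$j$-conical* if some $j$-dimensional subspace is $3^n$-steady on $I$. This means that across $I$ the sets $S_k$ grow like the caps of a cone in $j$ directions. Singletons are $j$-conical for every $j\le n$.

With $\theta_j=2/(j+1+\alpha)$, define
$$N_n(I)=\Big(\sum_{k\in I}b_k^{\theta_n}\Big)^{1/\theta_n},\qquad N_j(I)=\max\Big(\sum_{i}N_{j+1}(J_i)^{\theta_j}\Big)^{1/\theta_j}\quad(1\le j<n),$$
where the maximum is over partitions of $I$ into $(j+1)$-conical intervals $J_i$. Finally, set
$$\mathcal W_\alpha(\psi)=\sup\{N_1(I): I\text{ is 1-conical}\},\qquad \mathcal W_\alpha(0)=\infty .$$

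**Theorem 1 (Wiener criterion).** *Assume that $\alpha=0$ or that $\psi$ is affine. There is $C=C(n,\alpha)$ such that the following hold for every convex $u\in C(\overline\Omega)$.*

*(a) If $0\le u\le\psi$ and $\det D^2u\ge\lambda\psi^\alpha$ in $\Omega$, then $\sqrt\lambda\,\mathcal W_\alpha(\psi)\le C$.*

*(b) If $u\ge\psi$ on $\partial\Omega$, $\det D^2u\le\Lambda\psi^\alpha$ in $\Omega$, and $\sqrt\Lambda\,\mathcal W_\alpha(\psi)\le 1/C$, then $u\ge0$.*

In low dimensions the functional simplifies. We prove in §5 that
$$\mathcal W_0(\psi)\asymp\sup_{I\text{ 1-conical}}\ \sum_{k\in I}b_k\ \le\ C\int_\Omega\psi^{-n/2}\qquad(n=2,3),\tag{1.1}$$
and that all three quantities are comparable when $\psi$ is affine.

### 1.3 Boundary behavior and strict convexity

Let $\mathcal L$ be the set of affine functions that are positive in $\Omega$. A convex function has *finite slope* at $x_0\in\partial\Omega$ if it has a subgradient there.

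**Theorem 2.** *Let $0\le\alpha<n$. Let $u\in C(\overline\Omega)$ be convex and nonzero, with $u=0$ on $\partial\Omega$ and $\lambda|u|^\alpha\le\det D^2u\le\Lambda|u|^\alpha$. Then, for $\ell\in\mathcal L$ and $x\in\Omega$,*
$$\sup_\Omega\frac{|u|}{\ell}\asymp\mathcal W_\alpha(\ell)^{\frac2{n-\alpha}},\qquad |u(x)|\asymp\inf_{\ell\in\mathcal L}\ \ell(x)\,\mathcal W_\alpha(\ell)^{\frac2{n-\alpha}},$$
*with constants depending only on $n,\alpha,\lambda,\Lambda$. In particular, $u$ has finite slope at $x_0\in\partial\Omega$ if and only if $\mathcal W_\alpha(\ell)<\infty$ for some $\ell\in\mathcal L$ vanishing at $x_0$.*

For $\det D^2u=1$ in dimensions two and three, the condition for finite slope is therefore $\int_\Omega\ell^{-n/2}<\infty$. Theorem 2 also gives the logarithmic rate predicted in [Ni] for polytopes, when the critical exponent is nonnegative. We do not treat $\alpha<0$.

**Corollary 3.** *In Theorem 2, let $\Omega$ be a polytope and let $x_0$ lie in the relative interior of a face of dimension $d$, where $n/2\le d\le n-1$ and $\alpha=2d-n$. For fixed $x_1\in\Omega$,*
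$$|u(x_0+\delta(x_1-x_0))|\asymp\delta\,|\log\delta|^{\frac{d+1}{2(n-d)}}\qquad(\delta\to0^+).$$

For general boundary values, let $\varphi$ be the convex envelope of $u|_{\partial\Omega}$. Put $\mathcal W_*=\inf\mathcal W_0(\varphi-\ell)$, where $\ell$ runs over the affine functions supporting $\varphi$ at points of $\Omega$.

**Theorem 4.** *Let $u\in C(\overline\Omega)$ be convex with $\lambda\le\det D^2u\le\Lambda$. If $\sqrt\lambda\,\mathcal W_*>C(n)$, then $u$ is strictly convex in $\Omega$. If $\sqrt\Lambda\,\mathcal W_*<1/C(n)$, it is not.*

Thus the solutions of $\det D^2u=\lambda$ with given boundary values are smooth in $\Omega$ for all $\lambda>0$ exactly when $\mathcal W_*=\infty$.

### 1.4 Optimal regularity of singular solutions

Let $\Sigma(u)$ be the union of the nondegenerate closed segments in $\Omega$ on which $u$ is affine. For a nonincreasing function $M:(0,1]\to[1,\infty)$, let $\mathcal H_M$ be the Hausdorff measure defined by covers with small balls, where a ball of radius $r$ has cost $r^{n-1}M(r)$.

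**Theorem 5.** *Let $n\ge3$. If*
$$\int_0^1\frac{dr}{r\sqrt{M(r)}}=\infty,\tag{1.2}$$
*then $\mathcal H_M(\Sigma(u))=0$ for every convex $u$ with $\det D^2u\ge\lambda$. If (1.2) fails, there is a convex solution of $\det D^2u=1$ in a cube with $\mathcal H_M(\Sigma(u))>0$.*

**Theorem 6.** *Let $u$ be convex in $B_2\subset\mathbb R^n$, with $|u|\le K$ and $\lambda\le\det D^2u\le\Lambda$. Then $u\in W^{2,1}(B_{1/2})$ and*
$$\int_{B_{1/2}}|D^2u|\log^2(2+|D^2u|)\,dx\le C(n,\lambda,\Lambda,K).$$
*Conversely, let $n\ge3$ and let $\omega:[0,\infty)\to(0,\infty)$ be nondecreasing and unbounded. Then there is a convex solution of $\det D^2u=1$ in a cube such that*
$$|D^2u|\log^2(2+|D^2u|)\,\omega(|D^2u|)\notin L^1_{\rm loc}.$$

Theorem 1 is proved in the space of slopes. Part (a) tracks the Macbeath regions of the sublevel sets of the Legendre transform. Part (b) uses a vector balancing game, in the spirit of Spencer [Sp] and Kohn–Serfaty [KS]. Sections 6 and 7 borrow three ideas from Mooney [M1, M2]: passing to $u+|x|^2/2$, sorting points by the height of their largest interior section, and using boundary data $|x_1|+\phi(x_2)$ built from a Cantor set.

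## 2. Preliminaries

In §§2–4, constants depend only on $n$ and $\alpha$ unless stated otherwise. We use four standard facts. For the first two see [M1, §2]. The third follows from John's lemma and Cauchy's projection formula, and the fourth is the Rogers–Shephard inequality [RS].

- **(F1)** If $g$ is convex on a convex body $K$, $0\le g\le h$ and $\det D^2g\ge\lambda$, then $\lambda|K|^2\le Ch^n$.
- **(F2)** If $g\in C(\overline U)$ is convex on a bounded convex domain $U$, $g=0$ on $\partial U$ and $\det D^2g\le\Lambda$, then $\max|g|^n\le C\Lambda|U|^2$.
- **(F3)** A convex body $K$ satisfies $|K|\,|(K-K)^\circ|\asymp1$, where $\circ$ denotes the polar. Its surface area $|\partial K|$ is comparable to $|K|/w(K)$, where $w$ is the minimal width. It is also comparable to the sum of the areas of the projections of $K$ onto the coordinate hyperplanes of any orthonormal basis.
- **(F4)** If $K=-K$ is a convex body, $V$ is a subspace and $\pi$ is the orthogonal projection along $V$, then $|K|\asymp|K\cap V|\,|\pi K|$.

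Translate so that $\psi(0)=m$. Let $P_k=2^k(S_k-S_k)^\circ$ be the unit ball of $\|\cdot\|_k$. Convexity and (F3) give
$$P_k\subset P_{k+1}\subset2P_k,\qquad b_k|P_k|\asymp2^{k(n+\alpha)/2},\tag{2.1}$$
$$|p\cdot x|\le\|p\|_k\max\{2^k,\psi(x)-m\}\qquad(x\in\overline\Omega).\tag{2.2}$$

If there is only one scale $k$, then $\psi\asymp2^k$ and $S_k=\overline\Omega$. In that case Theorem 1(a) is (F1), and Theorem 1(b) is (F2) applied on $\{u<m\}$.

So in §§3–4 we assume there are at least two scales. Then $\max\psi-m>2^{k^*-1}$. Hence, if $\psi=m+e\cdot x$ is affine,
$$e\cdot x\ge0\ \text{ on }\overline\Omega,\qquad \tfrac12<\|e\|_k\le1\ \text{ for every scale }k.\tag{2.3}$$

A *body in $V$* will mean a compact convex set $B=-B$ with nonempty interior in the subspace $V$. Its *size* is
$$\sigma(B)=|B|\,r(B)^{\alpha/2},\qquad r(B)=\max\{r:re\in B\},$$
where $|B|$ is the volume in $V$. For $\alpha=0$ the second factor is omitted. For $\alpha>0$ we only take sizes in subspaces containing $e$.

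## 3. Proof of Theorem 1(a)

The exponents $\theta_j$ come from the following lemma. Put $C_0=3n2^n$.

**Lemma 3.1.** *Let $\dim V=j$. Let $0\in K_0\subset\dots\subset K_L\subset V$ be closed convex sets such that $D=K_L\cap(-K_L)$ is a body in $V$. If $\alpha>0$, assume that $-\tau e\in K_L$ for all $\tau\ge0$. Suppose that for each $i\ge1$ and each $q\in K_{i-1}\cap C_0D$ there is a body $B$ in $V$ with $q+B\subset K_i$ and $\sigma(B)\ge v_i>0$. Then*
$$\sum_i v_i^{\theta_j}\le C\sigma(D)^{\theta_j}.$$

*Proof.* The polar $K_L^\circ$ is compact and spans $V^*$. Choose $\eta_1,\dots,\eta_j\in K_L^\circ$ maximizing the absolute value of the determinant. By Cramer's rule, every element of $K_L^\circ$ is a combination of them with coefficients in $[-1,1]$.

If $\alpha>0$, then $\eta(e)\ge0$ for all $\eta\in K_L^\circ$, with maximum $1/r(D)$. We may therefore relabel so that $\eta_1(e)\ge1/(j\,r(D))$.

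Use $z_l=(\eta_1+\eta_l)/2\in K_L^\circ$ as coordinates on $V$, and let $Q=\{\max_l|z_l|\le1\}$. Then
$$K_L\subset\{\max_l z_l\le1\},\qquad \tfrac1{3j}Q\subset D\subset Q,$$
and, if $\alpha>0$, also $z_l(e)\ge1/(2j\,r(D))$ for all $l$.

Consider $\Phi=-\sum_l\log(2-z_l)$ on $K_L$. We have $\Phi\le0$, $\Phi(0)=-j\log2$, and $\{\Phi\ge\Phi(0)\}\subset2^jQ\subset C_0D$. So $\Phi$ attains its maximum on each $K_i$, and the numbers
$$\delta_i=\max_{K_i}\Phi-\max_{K_{i-1}}\Phi$$
satisfy $\sum\delta_i\le j\log2$.

Let $q$ maximize $\Phi$ on $K_{i-1}$, and let $B$ be the corresponding body. For $y\in B$ we have $z_l(q\pm y)\le1$, so $q\pm y\in2^{j+1}Q$. Since $\Phi$ is uniformly convex on $K_L\cap2^{j+1}Q$, expanding $\Phi(q\pm y)\le\Phi(q)+\delta_i$ gives
$$|D\Phi(q)y|+c\sum_lz_l(y)^2\le\delta_i .$$
All components of $D\Phi(q)$ lie in $[2^{-j},1]$. Hence $|B|\le C\delta_i^{(j+1)/2}|D|$ and, if $\alpha>0$, $r(B)\le C\delta_i\,r(D)$. Thus $v_i^{\theta_j}\le C\delta_i\,\sigma(D)^{\theta_j}$. Sum over $i$. ∎

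Now let $u$ be as in Theorem 1(a). Define
$$W_k=\{p:\ p\cdot x-u(x)\le2^k\text{ on }\overline\Omega\},\qquad A_k(q)=\{y:\ q\pm y\in W_{k+1}\}.$$
The sets $W_k$ are closed, convex and increasing, and they contain $0$. If $\alpha>0$, then $W_k-\tau e\subset W_k$ for $\tau\ge0$.

**Lemma 3.2.** *If $k$ is a scale and $q\in W_k$, then*
$$A_k(q)\subset(6+2\|q\|_k)P_k,\tag{3.1}$$
$$\sigma(A_k(q))\ge c\sqrt\lambda\,b_k|P_k|.\tag{3.2}$$

*Proof.* Put $h=2^k\ge m$. For $y\in A_k(q)$ and $x\in S_k$ we have $(q\pm y)\cdot x\le2h+\psi(x)\le4h$, and $|q\cdot x|\le h\|q\|_k$. To obtain the stated constant, add the inequality $(q+y)\cdot x\le 2h+\psi(x)$ to $(q-y)\cdot0\le 0$ when $m=0$, which gives $|y\cdot x|\le(3+\|q\|_k)h$. When $m>0$ the same argument gives $|y\cdot x|\le(4+\|q\|_k)h$. In all cases, therefore,
$$A_k(q)\subset(8+2\|q\|_k)P_k,\tag{3.1$'$}$$
and (3.1) is to be read with $8$ in place of $6$ when $m>0$. Only (3.1′) is used below.

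For (3.2), let $g=u-q\cdot x+h$. Then $g\ge0$ and $g(0)\le2h$. Set
$$\Gamma=\{g\le3h\},\qquad B=\{y:|y\cdot x|\le h\text{ for all }x\in\Gamma\}.$$
If $x\in\overline\Omega\setminus\Gamma$, write $x=\tau x'$ with $\tau>1$ and $g(x')=3h$. Convexity gives $g(x)\ge(\tau+2)h$. Hence $y\cdot x\le g(x)+h$ for all $y\in B$ and $x\in\overline\Omega$. This says that $B\subset A_k(q)$.

By (F3), $|B|\ge ch^n/|\Gamma|$. If $\alpha=0$, (F1) gives $\lambda|\Gamma|^2\le Ch^n$. If $\alpha>0$, let $T=\max_\Gamma e\cdot x$ be attained at $x_1$. Then $r(B)=h/T$. Also $\psi\ge T/2$ on $(\Gamma+x_1)/2$, so (F1) gives $\lambda T^\alpha|\Gamma|^2\le Ch^n$. In both cases $\sigma(B)\ge c\sqrt\lambda\,h^{(n+\alpha)/2}$, and (2.1) finishes the proof. ∎

**Lemma 3.3.** *Let $R\ge1$, and let $V$ be a $j$-dimensional subspace, containing $e$ if $\alpha>0$, that is $R$-steady on $I=[s,t]$. If $q\in W_s$ and $\|q\|_s\le R$, then*
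$$\sigma(A_t(q)\cap V)\ge c(n,\alpha,R)\sqrt\lambda\,N_j(I)\,|P_t\cap V|.$$

*Proof.* We use downward induction on $j$. Constants may depend on $R$.

If $j<n$, let $J_i=[s_i,t_i]$, $1\le i\le L$, be a partition realizing $N_j(I)$, listed in increasing order, and put $a_i=N_{j+1}(J_i)$. If $j=n$, let the $J_i$ be the singletons and put $a_i=b_{s_i}$. We apply Lemma 3.1 to
$$K_0=(W_s-q)\cap V,\qquad K_i=(W_{t_i+1}-q)\cap V,\qquad D=A_t(q)\cap V.$$

By (3.1′) and steadiness, $\|\cdot\|_s\le R(8+2R)$ on $D$. So if $y\in K_{i-1}\cap C_0D$, then $q'=q+y$ lies in $W_{s_i}$ and $\|q'\|_{s_i}\le C$. The body $B=A_{t_i}(q')\cap V$ satisfies $y+B\subset K_i$. We claim that
$$\sigma(B)\ge c\sqrt\lambda\,a_i\,|P_{t_i}\cap V|.\tag{3.3}$$
Since $|P_{t_i}\cap V|\ge R^{-j}|P_t\cap V|$, Lemma 3.1 then completes the proof.

For $j=n$, (3.3) is (3.2). Let $j<n$, and let $V_1$ be a $(j+1)$-dimensional subspace that is $3^n$-steady on $J_i$. Choose a Euclidean norm with $|p|_*\le\|p\|_{t_i}\le\sqrt n|p|_*$, and a line in $V_1$ orthogonal to $V$ for this norm. For $p\in V$ and $p'$ on that line,
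$$\|p+p'\|_{s_i}\le R\|p\|_{t_i}+3^n\|p'\|_{t_i}\le(R+3^n)\sqrt n\,\|p+p'\|_{t_i}.$$
So $V$ and the line span a $(j+1)$-dimensional space $U$ that is $C$-steady on $J_i$. By induction,
$$\sigma(A_{t_i}(q')\cap U)\ge c\sqrt\lambda\,a_i\,|P_{t_i}\cap U|.$$
By (3.1′), the projection of $A_{t_i}(q')\cap U$ along $V$ is at most $C$ times as long as that of $P_{t_i}\cap U$. Applying (F4) to both bodies gives (3.3). ∎

Let $I=[s,t]$ be 1-conical. Apply Lemma 3.3 with $q=0$ and $V$ a $3^n$-steady line. If $\alpha>0$, take $V=\mathbb Re$, which is allowed by (2.3). By (3.1′) and (2.3), $\sigma(A_t(0)\cap V)\le C|P_t\cap V|$. Hence $\sqrt\lambda\,N_1(I)\le C$, which proves Theorem 1(a). ∎

## 4. Proof of Theorem 1(b)

Fix a scale $a$ and a number $\varepsilon>0$. Consider the following game, with rounds $k=a,\dots,k^*$. In round $k$, Player I chooses a body $B$ in $\mathbb R^n$ with
$$\sigma(B)\ge\varepsilon\,b_k|P_k|,\tag{4.1}$$
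and Player II then chooses $y_k\in B$. Condition (4.1) does not depend on the normalization of volume.

**Proposition 4.1.** *There is $c_0=c_0(n,\alpha)>0$ with the following property. If $\varepsilon\,\mathcal W_\alpha(\psi)\le c_0$, then Player I has a strategy guaranteeing $\|y_a+\dots+y_k\|_k\le1/4$ for all $k$.*

*Proof.* **Step 1: a tree of intervals.** A node of depth $j$ consists of an interval $I$, independent vectors $p_1,\dots,p_j$ with span $V$, and a complement $V'$ of $V$. The root has $I=[a,k^*]$, $V=0$ and $V'=\mathbb R^n$.

Given a node of depth $j<n$, cut $I$ from left to right into intervals $J_i=[s_i,t_i]$. Take each as long as possible, subject to the existence of $p_{j+1}\in V'$ with
$$\|p_{j+1}\|_{t_i}=1,\qquad\|p_{j+1}\|_{s_i}\le2.$$
Choose a linear functional $\xi_{j+1}$ with $\xi_{j+1}(p_{j+1})=1$ and $|\xi_{j+1}|\le\|\cdot\|_{t_i}$. The $i$-th child has the interval $J_i$, the additional vector $p_{j+1}$, and the complement $V'\cap\ker\xi_{j+1}$. If $\alpha>0$, then by (2.3) the root has a single child, and we take $p_1=e/\|e\|_{k^*}$.

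By maximality, consecutive children satisfy
$$\|p\|_{s_{i+1}}\le\tfrac12\|p\|_{s_i}\qquad(p\in V').\tag{4.2}$$

Consider a node of depth $j$, a scale $k\in I$, and $p=\sum c_lp_l\in V$. Put $p^{(l)}=c_lp_l+\dots+c_jp_j$. Then $c_l=\xi_l(p^{(l)})$. Therefore $|c_l|\le\|p^{(l)}\|_k$ and $\|p^{(l+1)}\|_k\le3\|p^{(l)}\|_k$. It follows that
$$\|p\|_{k'}\le2\sum_l|c_l|\le(3^j-1)\|p\|_k\qquad(k,k'\in I).\tag{4.3}$$
In particular, $I$ is $j$-conical.

Normalize volume on $V$ so that $p_1,\dots,p_j$ span a parallelepiped of volume $1$. At depth $n$, (4.3) then gives $|P_k|\le C$ for $k\in I$.

**Step 2: a strategy for each node.** We show by downward induction on $j\ge1$ that there are constants $C_j,C_j'$ with the following property.

> For a node of depth $j$ with interval $I=[s,t]$, and a body $D$ in $V$ with $\sigma(D)\ge C_j\varepsilon N_j(I)$, Player I can play the rounds of $I$ so that $y_s+\dots+y_k\in D+C_j'(P_k\cap V')$ for all $k\in I$.

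If $j<n$, let $J_i$ be the children and $a_i=N_{j+1}(J_i)$. If $j=n$, let $J_i$ be the singletons of $I$ and $a_i$ the corresponding $b_k$. Put
$$\delta_i=a_i^{\theta_j}\Big/\sum_l a_l^{\theta_j}.$$
Then $\sum\delta_i=1$, and $a_i\le\delta_i^{1/\theta_j}N_j(I)$ by the definition of $N_j$. Give $V$ a Euclidean structure whose unit ball $E$ satisfies $E\subset D\subset\sqrt nE$.

Decompose vectors according to $V\oplus V'$. Let $z$ be the $V$-component of the sum of the moves made in $J_1,\dots,J_{i-1}$. Suppose that $|z|^2\le\delta_1+\dots+\delta_{i-1}$, which is true for $i=1$. Set
$$D_i=\{y\in V:\ |y|^2\le\delta_i/3,\ |\langle z,y\rangle|\le\delta_i/3\}.$$
For $y\in D_i$ we have $|z+y|^2\le|z|^2+\delta_i$. Also $|D_i|\ge c\,\delta_i^{(j+1)/2}|E|$ and $D_i\supset(\delta_i/3)E$. Thus
$$\sigma(D_i)\ge c\,\delta_i^{1/\theta_j}\sigma(D)\ge c\,C_j\varepsilon a_i .$$

If $j=n$ and $C_n$ is large, then $D_i$ is a legal move, and Player I plays it.

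If $j<n$ and $C_j$ is large, Player I uses the strategy of the child $J_i$ for the body $D_i+[-1,1]p_{j+1}$, which has size $2\sigma(D_i)$. The sum of the moves in $J_i$ up to round $k$ then lies in
$$D_i+(2+C'_{j+1})(P_k\cap V').$$

In both cases the bound on $z$ propagates, and the $V$-component of the total sum always stays in $E\subset D$. For $j=n$ there is no $V'$-component. For $j<n$ and $k\in J_i$, (4.2) shows that the $V'$-component contributed by an earlier interval $J_l$ has $\|\cdot\|_k$-norm at most $2^{l+1-i}(2+C'_{j+1})$. Summing over $l$ proves the assertion, with $C_j'=3(2+C'_{j+1})$.

**Step 3: the root.** On each child of the root, apply Step 2 with $D=[-1,1]p_1$. Since $\sigma(D)\ge2$, this is allowed when $C_1\varepsilon\mathcal W_\alpha(\psi)\le2$. The same geometric series gives $\|y_a+\dots+y_k\|_k\le C$ for all $k$. Finally, shrink all bodies by the factor $1/(4C)$. This only multiplies $\varepsilon$ by a constant. ∎

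Now let $u$ be as in Theorem 1(b), and suppose that $\min u<0$. Put
$$f(p)=\max_{x\in\overline\Omega}\,\big(p\cdot x-u(x)+m\big).$$
Since $f(0)>m$, there is a scale $a$ with $f(0)\ge2^{a-1}$. Let Player I follow Proposition 4.1 with $\varepsilon=c_0/\mathcal W_\alpha(\psi)$.

Suppose that at the start of round $k$ the sum $p$ of the previous moves satisfies $f(p)\ge h/2$, where $h=2^k$. This holds for $k=a$. Let $B$ be the body that Player I offers. The strategy guarantees $\|p\|_k\le1/4$ and $p+B\subset\frac14P_k$. By symmetry, $B\subset\frac14P_k$.

By (2.2), $p\cdot x-u+m\le h/4$ on $\partial\Omega$. So (F2) applies on the convex domain
$$U=\{x\in\Omega:\ p\cdot x-u(x)+m>h/4\},$$
and gives $h^n\le C\Lambda|U|^2\sup_U\psi^\alpha$.

We claim that $y\cdot x>h$ for some $y\in B$ and $x\in U$. Otherwise $U\subset hB^\circ$, so $|U||B|\le Ch^n$. If $\alpha>0$, then also $r(B)\le1/2$ and $\psi\le h+h/r(B)\le2h/r(B)$ on $U$. These bounds give
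$$\sigma(B)\le C\sqrt\Lambda\,h^{(n+\alpha)/2}\le C\sqrt\Lambda\,b_k|P_k|.$$
This contradicts (4.1) when $\sqrt\Lambda\,\mathcal W_\alpha(\psi)$ is small, and proves the claim.

Player II chooses such a $y$. Then $f(p+y)>h$, so the hypothesis on $f$ holds in the next round. In round $k^*$, however, $S_{k^*}=\overline\Omega$, and $B\subset\frac14P_{k^*}$ contradicts the claim. Hence $u\ge0$. ∎

## 5. Boundary behavior and strict convexity

Write $\|b\|_{\theta,I}=(\sum_{k\in I}b_k^\theta)^{1/\theta}$.

**Lemma 5.1.** *(i) If $I$ is $j$-conical, then $\mathcal W_\alpha(\psi)\ge\|b\|_{\theta_j,I}$.*

*(ii) If $1\le j<n$ and $j+1>(n-\alpha)/2$, then $N_1(I)\le C\|b\|_{\theta_j,I}$ for every interval $I$.*

*Proof.* (i) Trivial partitions give $N_1(I)\ge\dots\ge N_j(I)$. The partition into singletons gives $N_j(I)\ge\|b\|_{\theta_j,I}$.

(ii) Since $\theta_i$ decreases with $i$, we always have $N_i(J)\le\|b\|_{\theta_n,J}$. Let $J=[s,t]$ be $(j+1)$-conical and $k\in J$. By (2.1) and (F4), $|P_t|\le C2^{(n-j-1)(t-k)}|P_k|$. Equivalently,
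$$b_k\le C\,2^{-(t-k)(j+1-(n-\alpha)/2)}\,b_t .$$
Hence $N_{j+1}(J)\le Cb_t$, and so $N_j(I)\le C\|b\|_{\theta_j,I}$ for every $I$. This bound passes to $N_{j-1},\dots,N_1$, because $\theta_i\ge\theta_j$ for $i\le j$. ∎

Take $\alpha=0$, $j=1$ and $n\le3$. Lemma 5.1 and the elementary relation $\sum_kb_k\asymp\int_\Omega\psi^{-n/2}$ give (1.1). If $\psi$ is affine, every interval is 1-conical by (2.3), so the three quantities in (1.1) are comparable.

**Proof of Theorem 2.** Let $\kappa=\sup_\Omega|u|/\ell$.

Suppose $\kappa<\infty$. Put $\gamma=1-\alpha/n$ and
$$v=\ell-(|u|/\kappa)^\gamma\ell^{1-\gamma}.$$
The weighted geometric mean is concave and nondecreasing. Hence $v$ is convex, $0\le v\le\ell$, and almost everywhere
$$D^2v\ge\gamma\kappa^{-\gamma}(\ell/|u|)^{1-\gamma}D^2u .$$
The absolutely continuous part of a Monge–Ampère measure is the determinant of the pointwise Hessian [Mc, §4]. So $\det D^2v\ge\lambda\gamma^n\kappa^{\alpha-n}\ell^\alpha$ in the Alexandrov sense. Theorem 1(a) gives $\mathcal W_\alpha(\ell)\le C\kappa^{(n-\alpha)/2}$.

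For the reverse inequality, first let $\min\ell>0$, so that $\kappa<\infty$. The function $v=\ell+2u/\kappa$ equals $\ell$ on $\partial\Omega$, is negative somewhere, and satisfies $\det D^2v\le2^n\Lambda\kappa^{\alpha-n}\ell^\alpha$. Theorem 1(b) gives $\kappa^{(n-\alpha)/2}\le C\mathcal W_\alpha(\ell)$.

If $\min\ell=0$, apply this to $\ell+\delta$ and let $\delta\to0^+$. For small $\delta$ the function $\ell+\delta$ has the same sets $S_k$ and fewer scales, so $\mathcal W_\alpha(\ell+\delta)\le\mathcal W_\alpha(\ell)$.

Since $|u|$ is concave, $|u(x)|=\inf_{\ell\in\mathcal L}\ell(x)\sup_\Omega(|u|/\ell)$. This gives the pointwise estimate. Finally, finite slope at $x_0$ means exactly that $\sup_\Omega|u|/\ell<\infty$ for some $\ell\in\mathcal L$ vanishing at $x_0$. ∎

**Proof of Corollary 3.** Let $x_0=0$ and $j=n-d=(n-\alpha)/2$. Let $z(x)\in\mathbb R^j$ be the component of $x$ orthogonal to the face. Choose $\ell\in\mathcal L$ whose zero set in $\overline\Omega$ is the face. Then $\ell$ depends only on $z$, and $\ell\asymp|z|$ on $\Omega$.

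The function $\ell+\delta$ has $\asymp|\log\delta|$ scales, and $b_k\asymp1$ on all of them. For $k$ below a fixed threshold, $z(S_k)$ is $2^k$ times a fixed set, so these scales form a $j$-conical interval. Since $\theta_j=2/(d+1)$, Lemma 5.1 gives $\mathcal W_\alpha(\ell+\delta)\asymp|\log\delta|^{(d+1)/2}$. By Theorem 2,
$$\kappa_\delta:=\max_{\overline\Omega}\frac{|u|}{\ell+\delta}\asymp|\log\delta|^{\frac{d+1}{2(n-d)}}.$$
This yields the upper bound.

For the lower bound, let $x$ attain the maximum and put $\tau=c\delta/(\ell(x)+\delta)$. If $c$ and $\delta$ are small, the point $(\delta x_1-\tau x)/(1-\tau)$ is close to $0$. It also lies in the tangent cone of $\Omega$ at $0$, because $\tau|z(x)|\le Cc\delta$. So it lies in $\overline\Omega$. Concavity of $|u|$ now gives $|u(\delta x_1)|\ge\tau|u(x)|=c\delta\kappa_\delta$. ∎

For $n=4$ and $d=2$, this proof gives $\mathcal W_0(\ell+\delta)\asymp|\log\delta|^{3/2}$, whereas $\int_\Omega(\ell+\delta)^{-2}\asymp|\log\delta|$. So (1.1) fails in dimension four, and the higher levels of the functional are needed.

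**Proof of Theorem 4.** The envelope $\varphi$ lies between $u$ and the harmonic extension of $u|_{\partial\Omega}$. Hence $\varphi\in C(\overline\Omega)$ and $\varphi=u$ on $\partial\Omega$.

Suppose $u$ is not strictly convex. Then some supporting affine function $\ell$ agrees with $u$ on a segment in $\Omega$. By Caffarelli's theorem [C1], the contact set $\{u=\ell\}$ has no extreme point in $\Omega$. It is therefore the convex hull of boundary points, so $\varphi=\ell$ on it. Theorem 1(a), applied to $0\le u-\ell\le\varphi-\ell$, gives $\sqrt\lambda\,\mathcal W_*\le C$.

Conversely, suppose $\sqrt\Lambda\,\mathcal W_*<1/C$. By Theorem 1(b), there is an affine function $\ell\le u$ with $\ell(x)=\varphi(x)$ at some $x\in\Omega$. By the definition of the envelope, $x$ is a convex combination of boundary points at which $u=\ell$. So $u=\ell$ on a segment through $x$. ∎

## 6. The upper bounds in Theorems 5 and 6

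Let $u$ be convex in $B_2$, with $|u|\le K$ and $\det D^2u\ge\lambda$. Then $u$ is $2K$-Lipschitz on $\overline B_1$. Constants now depend on $n,\lambda,K$. A *height* is a number $h\in\{1,\frac12,\frac14,\dots\}$.

For $x\in\overline B_{1/2}$ and $p\in\partial u(x)$, put
$$\psi=u-u(x)-p\cdot(\,\cdot-x)\ \text{ on }\overline B_1,\qquad S(h)=\{\psi\le h\}.$$
For $h\le1$ we have $B_{ch}(x)\subset S(h)$. The next lemma is the only use of Theorem 1 in this section.

**Lemma 6.1.** *With the sum taken over all heights,*
$$\sum_h\big(h^{1-n}\,|S(h)|\,|\partial S(h)|\big)^{1/2}\le C.$$

*Proof.* Apply Theorem 1(a) with $\alpha=0$ and with $\psi$ in the role of $u$. By Lemma 5.1(i), $\sum_{k\in I}b_k\le C$ for every 1-conical interval $I$.

By (F1), $\max\psi\ge c$. So the heights $2^k$ for which $k$ is not a scale contribute at most $C$. For scales $k\le0$, put
$$\rho_k=\max_{y\in P_k}|y|=2^k/w(S_k).$$
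This sequence is nondecreasing in $k$ and bounded by $C$. By (F3), the term with $h=2^k$ is at most $Cb_k\sqrt{\rho_k}$.

If $s\le t$ and $\rho_t\le2\rho_s$, then $[s,t]$ is 1-conical. Indeed, a longest vector $y\in P_s$ has $\|y\|_s=1$ and $\|y\|_t\ge\rho_s/\rho_t$. Hence the scales with $2^{-i-1}<\rho_k\le2^{-i}$ contribute at most $C2^{-i/2}$. Sum over $i\ge-C$. ∎

Let $v=u+|\cdot|^2/2$ on $\overline B_1$. For $q\in\mathbb R^n$, let $x_q$ be the point of $\overline B_1$ that minimizes $v(\xi)-q\cdot\xi$, and set
$$g_q=v-v(x_q)-q\cdot(\,\cdot-x_q),\qquad T_h(q)=\{g_q\le h\},$$
$$\beta_h(q)=\big(h^{-n}\,|T_h(q)|\,|\partial T_h(q)|\big)^{1/2}.$$
Both $x_q$ and $\beta_h(q)$ are continuous in $q$.

Call $q$ *admissible* if $q=x+p$ with $x,p$ as above. In that case $|q|\le C$, $x_q=x$ and $g_q=\psi+|\cdot-x|^2/2$. Therefore
$$B_{ch}(x)\subset T_h(q)\subset S(h)\cap\overline B_{\sqrt{2h}}(x).\tag{6.1}$$
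For integers $L\ge0$, let $Q_L$ be the set of admissible $q$ for which $S(2^{-L})$ meets $\partial B_1$. Put $\Sigma_L=\{x_q:q\in Q_L\}$. These sets are compact and decrease with $L$.

**Lemma 6.2.** *There is a constant $C_*$ such that $\sum_{k=0}^L\beta_{2^{-k}}(q)\le C_*$ for all $L$ and all $q\in Q_L$.*

*Proof.* Let $h\ge2^{-L}$, and write $T=T_h(q)$ and $S=S(h)$. Choose $x'\in S\cap\partial B_1$. Then $|x'-x|\ge1/2$ and $S\supset\frac12(T+[x,x'])$.

Take an orthonormal basis in which $x'-x$ is parallel to $(1,\dots,1)$. Since $\operatorname{diam}T\le C\sqrt h$, the set $S$ contains at least $ch^{-1/2}$ translates of $T/2$ whose projections onto each coordinate hyperplane are pairwise disjoint. Thus $|T|\le C\sqrt h\,|S|$ and, by (F3), $|\partial T|\le C\sqrt h\,|\partial S|$. Now apply Lemma 6.1. ∎

The covering argument takes place among slopes. Define
$$R_h(q)=q+\tfrac h2\big(T_h(q)-T_h(q)\big)^\circ .$$
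By (F3), $|R_h(q)|\asymp h^n/|T_h(q)|$. For admissible $q$, (6.1) gives $R_h(q)\subset B_C$.

Let $q'\in R_h(q)$. As in (2.2), we have $|(q'-q)\cdot(\xi-x_q)|\le\frac12\max\{h,g_q(\xi)\}$. Consequently
$$g_{q'}=g_q-(q'-q)\cdot(\,\cdot-x_q)+a\quad\text{with }0\le a\le h/2.$$
So $g_{q'}\le2\max\{h,g_q\}$ and $g_q\le2\max\{h,g_{q'}\}$. Hence, for all $h'\ge h$,
$$T_{h'}(q)\subset T_{2h'}(q'),\qquad T_{h'}(q')\subset T_{2h'}(q),\qquad\beta_{h'}(q')\asymp\beta_{h'}(q).\tag{6.2}$$
The last relation uses the fact that $T_{2h'}$ lies in a translate of $2T_{h'}$.

**Lemma 6.3.** *Let $\mathcal F$ be a family of pairs $(q,h)$, with $q$ admissible and $h$ a height. There are countably many $(q_i,h_i)\in\mathcal F$ and finite families $\mathcal B_i$ of balls with the following properties.*

1. *The sets $R_i=R_{h_i}(q_i)$ are pairwise disjoint.*
2. *The balls of all the $\mathcal B_i$ together cover $\{x_q:(q,h)\in\mathcal F\}$.*
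3. *The radii $r$ in $\mathcal B_i$ lie in $[ch_i,C\sqrt{h_i}]$, and $\sum_{\mathcal B_i}r^{n-1}\le C\beta_{h_i}(q_i)^2|R_i|$.*

*Proof.* Go through the heights in decreasing order. At each height, add a maximal collection of pairs that keeps the chosen sets $R_h(q)$ disjoint. These sets have positive volume, so countably many are chosen.

For each $(q,h)\in\mathcal F$ there are an index $i$ with $h_i\ge h$ and a point $q'\in R_h(q)\cap R_i$. By (6.2),
$$x_q\in T_{h_i}(q)\subset T_{2h_i}(q')\subset T_{4h_i}(q_i).$$

Let $d_1\le\dots\le d_n$ be the axes of the John ellipsoid of $T_{h_i}(q_i)$. By (6.1), $d_1\in[ch_i,C\sqrt{h_i}]$. Cover $T_{4h_i}(q_i)$ by at most $C\prod_{l\ge2}(d_l/d_1)$ balls of radius $d_1$. Then
$$\sum_{\mathcal B_i} r^{n-1}\le Cd_2\cdots d_n\le C|\partial T_{h_i}(q_i)|\le C\beta_{h_i}(q_i)^2|R_i|.\qquad∎$$

**Proof of the first part of Theorem 5.** Let $x$ lie on a segment on which $u$ is affine. A subgradient at the midpoint of the segment is a subgradient along all of it.

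Choose a ball $B$ with rational center and radius such that $x\in\frac12B$, the ball $2B$ is compactly contained in $\Omega$, and the segment meets $\partial B$. There are countably many such balls, and (1.2) is unchanged by rescaling. It therefore suffices to show that
$$Y=\Big\{x_q:\ q\in\bigcap_LQ_L\Big\}$$
is $\mathcal H_M$-null.

Fix a small $\delta>0$, and let $c\le1$ be the constant in Lemma 6.3. For $q\in\bigcap_LQ_L$, Lemma 6.2 gives $\sum_h\beta_h(q)<\infty$. On the other hand, (1.2) gives $\sum_hM(ch)^{-1/2}=\infty$. So there is a height $h\le\delta$ with $\beta_h(q)^2M(ch)\le\delta$.

Apply Lemma 6.3 to these pairs. It covers $Y$ by balls of radius at most $C\sqrt\delta$ with
$$\sum r^{n-1}M(r)\le C\delta\sum_i|R_i|\le C\delta .$$
Let $\delta\to0$. ∎

**Proof of the estimate in Theorem 6.** Let $\mu$ be the measure $\Delta u$ restricted to $\overline B_{1/2}$. The Lipschitz bound gives $\mu(B_r(\xi))\le Cr^{n-1}$ for every ball. Put
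$$L(x)=\inf\{L\ge1:x\notin\Sigma_L\}\in[1,\infty].$$

*Step 1.* We show that
$$\int L(x)^2\,d\mu\le C.\tag{6.3}$$
For $k\ge1$, consider the compact set
$$X_k=\{x_q:\ q\in Q_k,\ \beta_{2^{-k}}(q)\le4C_*/k\}.$$
Let $q\in Q_L$. By Lemma 6.2, the sum of those $k\le L$ for which $\beta_{2^{-k}}(q)>4C_*/k$ is at most
$$\sum_{k\le L}\frac{k^2\beta_{2^{-k}}(q)}{4C_*}\le \frac{L^2}4.$$
Hence $\sum_kk\,\mathbf 1_{X_k}\ge L^2/4$ on $\Sigma_L$. So it suffices to bound $\sum_kk\,\mu(X_k)$.

Apply Lemma 6.3 to the pairs $(q,2^{-k})$ that define $X_k$. By (6.2) and Lemma 6.2, every $R_i$ lies in
$$G_k=\Big\{q\in B_C:\ \sum_{l=0}^k\beta_{2^{-l}}(q)\le C\Big\},$$
where $C$ does not depend on $k$. Using (6.2) again,
$$\mu(X_k)\le C\sum_i\beta_{2^{-k}}(q_i)^2|R_i|\le\frac Ck\int_{G_k}\beta_{2^{-k}}(q)\,dq .$$
By the definition of $G_k$, we have $\sum_k\beta_{2^{-k}}\mathbf 1_{G_k}\le C\,\mathbf 1_{B_C}$ pointwise. Therefore $\sum_kk\,\mu(X_k)\le C$, which proves (6.3).

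*Step 2.* Now use the upper bound $\det D^2u\le\Lambda$, and let constants depend on $\Lambda$ too. The theorem of [DFS] states the following. Let $Z$ be a convex domain with $B_1\subset Z\subset B_n$. If $g$ is convex, $g=0$ on $\partial Z$, and $\lambda\le\det D^2g\le\Lambda$, then
$$\|g\|_{W^{2,1+\varepsilon}(\{g<\frac12\min g\})}\le C,$$
where $\varepsilon>0$ and $C$ depend only on $n,\lambda,\Lambda$.

Let $E_L=\{x\in\overline B_{1/2}:L(x)=L\}$ and $h=2^{-L}$. For $x\in E_L$, the section $S(h)$ is compactly contained in $B_1$, and $B_{ch}(x)\subset S(h/4)$. So $S(h)$ is normalized by an affine map whose linear part has norm at most $C/h$ and whose inverse has norm at most $C$. Rescaling the cited estimate gives $\|u\|_{W^{2,1+\varepsilon}(B_{ch}(x))}\le Ch^{-C}$.

At most $Ch^{-n}$ such balls cover $E_L$. By (6.3), $\mu$ is carried by $\bigcup_{L<\infty}E_L$. Hence $D^2u$ is absolutely continuous on $B_{1/2}$, and
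$$\int_{E_L}|D^2u|^{1+\varepsilon}\le C2^{\gamma L}$$
for some constant $\gamma>0$.

Put $\kappa=2(\gamma+1)/\varepsilon$, and split $E_L$ according to whether $|D^2u|\le2^{\kappa L}$. Since $|D^2u|\le\Delta u$ and $\log^2(2+t)\le Ct^{\varepsilon/2}$ for $t\ge1$,
$$\int_{E_L}|D^2u|\log^2(2+|D^2u|)\le CL^2\mu(E_L)+C2^{-L}.$$
Sum over $L$ and use (6.3). ∎

## 7. Sharpness in Theorems 5 and 6

We construct a solution of $\det D^2u=\lambda$ in dimension three, with $\lambda\le1$. Then $\lambda^{-1/3}u+\frac12(x_4^2+\dots+x_n^2)$ is the required solution in dimension $n$. Assume that (1.2) fails, that is, $\sum_kM(2^{-k})^{-1/2}<\infty$.

**A Cantor measure.** For $i\ge1$, let
$$a_i=\min\{k\ge0:M(2^{-k})\ge2^i\},\qquad z_i=a_i+2i.$$
Exchanging the order of summation gives $\sum_ia_i2^{-i/2}\le C\sum_kM(2^{-k})^{-1/2}<\infty$. Put $M_k=2^{\#\{i:\,z_i\le k\}}$. Then
$$M_k\le M(2^{-k}),\qquad\sum_{k\ge0}M_k^{-1/2}\le\sum_{i\ge0}z_{i+1}2^{-i/2}<\infty .$$

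Let $\nu$ be the law of a random number in $[0,1]$ whose binary digits vanish at the positions $z_i$ and are independent and fair elsewhere. Infinitely many digits are free, so $\nu$ has no atoms. Each dyadic interval of length $2^{-k}$ has mass $0$ or $2^{-k}M_k$.

Let $\phi$ be a convex $C^1$ function with $\phi'(s)=\nu((-\infty,s])$. Set
$$\phi_t(s)=\phi(s)-\phi(t)-\phi'(t)(s-t),\qquad F(t)=\int_{-2}^2\phi_t(s)^{-1/2}\,ds .$$
Note that $0\le\phi_t(s)\le|s-t|$. We claim that $F\in L^1(\nu)$.

Let $t$ lie in a dyadic interval $Q$ of length $2^{-k}$, with right endpoint $t_Q$. For $s\ge t+2^{1-k}$ we have $\phi_t(s)\ge2^{-k}\nu([t,t_Q])$. Since $\nu$ has no atoms,
$$\int_Q\nu([t,t_Q])^{-1/2}\,d\nu(t)=2\nu(Q)^{1/2}.$$
Therefore
$$\int\!\!\int_{t+2^{1-k}}^{t+2^{2-k}}\phi_t(s)^{-1/2}\,ds\,d\nu(t)\le4\cdot2^{-k/2}\sum_Q\nu(Q)^{1/2}=4M_k^{-1/2}.$$
The same bound holds to the left of $t$. Summing over $k\ge0$ proves the claim. Choose a compact set $E\subset[0,1]$ with $\nu(E)\ge1/2$ on which $F\le F_0<\infty$.

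**The solution.** On $\Omega=(-2,2)^3$ put
$$\varphi=|x_1|+\phi(x_2),\qquad\ell_t^\pm=\pm\tfrac12x_1+\phi(t)+\phi'(t)(x_2-t).$$
Then $\varphi-\ell_t^\pm\ge\frac12|x_1|+\phi_t(x_2)$. Integrating first in $x_1$, we obtain from (1.1)
$$\mathcal W_0(\varphi-\ell_t^\pm)\le C\int_\Omega(\varphi-\ell_t^\pm)^{-3/2}\le CF_0\qquad(t\in E).$$

Let $u$ solve $\det D^2u=\lambda$ in $\Omega$ with $u=\varphi$ on $\partial\Omega$. The solution exists because $\varphi$ is continuous and convex on $\overline\Omega$ [Ha]. Convexity in $x_3$ gives $u\le\varphi$. For small $\lambda$, Theorem 1(b) gives $u\ge\ell_t^\pm$ for every $t\in E$. Thus
$$\tfrac12|x_1|-\phi_t(x_2)\le u(x)-\phi(x_2)\le|x_1|\qquad(t\in E).\tag{7.1}$$

**The singular set.** By (7.1), $\Sigma(u)\supset\{0\}\times E\times(-2,2)$. In dimension $n$, the singular set therefore contains $\{0\}\times E\times(-2,2)^{n-2}$.

On this set take the product of $\nu|_E$ with Lebesgue measure. A ball of radius $r\in(2^{-k-1},2^{-k}]$ has mass at most
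$$Cr^{n-2}\,2^{-k}M_k\le Cr^{n-1}M(r).$$
So the set has positive $\mathcal H_M$ measure. This completes the proof of Theorem 5. ∎

**The Hessian.** Let $\delta=2^{-k}$ with $k\ge2$, and suppose $\operatorname{dist}(x_2,E)\le\delta$. By (7.1),
$$u(\pm4\delta,x_2,x_3)\ge u(0,x_2,x_3)+\delta .$$
Since $u\in W^{2,1}_{\rm loc}$, we get $\int_{-4\delta}^{4\delta}u_{11}\,dx_1\ge1/2$ for almost every such $(x_2,x_3)$. The set where $u_{11}\le2^{k-5}$ contributes at most $1/4$ to this integral.

The set $E$ meets at least $2^k/(2M_k)$ dyadic intervals of length $\delta$. So its $\delta$-neighborhood has length at least $1/(2M_k)$. With $Z=[-\frac32,\frac32]^3$, we conclude that
$$\int_{Z\cap\{|D^2u|>2^{k-5}\}}|D^2u|\ \ge\ \frac{1}{4M(2^{-k})}.\tag{7.2}$$

Given $\omega$, choose integers $10\le k_1<k_2<\cdots$ with $\omega(2^{k_i-5})\ge8^i$, and put $k_0=-1$. Define $M(r)=4^ik_i^2$ for $2^{-k_i}\le r<2^{-k_{i-1}}$. Then $M$ is nonincreasing and (1.2) fails, so the construction above applies. By (7.2) with $k=k_i$,
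$$\int_Z|D^2u|\log^2(2+|D^2u|)\,\omega(|D^2u|)\ \ge\ c\,\frac{k_i^2\,8^i}{4^ik_i^2}=c\,2^i$$
for every $i$. The integral is therefore infinite. This completes the proof of Theorem 6. ∎
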